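\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sT}{\mathcal T}
\newcommand{\sG}{\mathcal G}
\newcommand{\sP}{\mathcal P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Local systems of geometric origin on a Zariski general curve}
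\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the curves of genus $g\geq2$ which carry a rank two local system of geometric origin with infinite monodromy are not Zariski dense in $\sM_g$. No bound on the coefficient field is assumed. The same holds in every rank less than $2\sqrt{g+1}$ for local systems whose monodromy transformations are semisimple. The main new tool is a compactness theorem for the distribution of Galois conjugates on degenerating curves.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{LL}, Landesman and Litt prove that on an analytically very general curve of genus $g\geq2$, every local system of geometric origin of rank less than $2\sqrt{g+1}$ has finite monodromy. Here a local system is \emph{of geometric origin} if, over a dense open subset, it is a direct summand of $R^i\pi_*\C$ for a smooth proper morphism $\pi$. Their theorem discards countably many proper analytic subsets of $\sM_g$. It leaves open whether the exceptional curves are Zariski dense, and even whether every curve over $\bar\Q$ is exceptional. For $\mathrm{SL}_2$-local systems in genus two, Lam \cite{La} shows that there are only finitely many exceptional curves. His proof uses a feature of genus two: every non-unitary $\mathrm{SL}_2$-variation of Hodge structure is uniformizing. We settle the question of Zariski density in rank two for all genera.

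Curves are smooth, projective and complex unless said otherwise, and VHS stands for polarizable complex variation of Hodge structure. Call a local system \emph{Hodge integral} if its monodromy eigenvalues are algebraic integers and each of its $\mathrm{Aut}(\C)$-conjugates underlies a VHS. Local systems of geometric origin are Hodge integral (see \cite[\S1.2]{LL}). Say that a local system is \emph{of compact type} if all its monodromy transformations are semisimple. This holds, for instance, if one of its conjugates is unitary.

\begin{theorem}\label{main}
Let $g\geq2$. There is a nonempty Zariski open subset $U\subset\sM_g$ such that a Hodge integral local system on a curve in $U$ has finite monodromy in each of the following cases:
\begin{itemize}
\item[(i)] its rank is at most two;
\item[(ii)] its rank is less than $2\sqrt{g+1}$ and it is of compact type.
\end{itemize}
\end{theorem}

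Note that $U$ contains curves defined over $\bar\Q$. The first cohomology of an abelian scheme of $\mathrm{GL}_2$-type is a sum of rank two local systems, so we obtain the following

\begin{corollary}
Every abelian scheme of $\mathrm{GL}_2$-type, of any dimension, over a curve in $U$ is isotrivial. In particular, such a curve has no nonconstant map to any Hilbert modular stack.
\end{corollary}

Theorem \ref{main} follows from a statement valid in all ranks. Let $\sT$ be the Teichm\"uller space, $X_t$ the curve given by $t\in\sT$, and $\Gamma$ its fundamental group. For an irreducible representation $\rho$ of $\Gamma$, set
$$\NL(\rho)=\{t\in\sT:\ \rho\text{ underlies a VHS on }X_t\}.$$

\begin{theorem}\label{structure}
Let $g,r\geq2$. There is a closed algebraic subset $H_r\subset\sM_g$ with the following properties:
\begin{itemize}
\item[(i)] $H_r$ contains every curve carrying an irreducible Hodge integral local system of rank $r$ with infinite monodromy, assumed to be of compact type if $r>2$;
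\item[(ii)] each irreducible component of the preimage of $H_r$ in $\sT$ lies in $\NL(\rho)$ for some irreducible non-unitary $\rho$ of rank $r$.
\end{itemize}
\end{theorem}

\begin{remark}
Deligne's finiteness theorem \cite{De} and Simpson's conjecture on the non-abelian Hodge locus \cite[\S12]{Si97} concern $\Z$-local systems of a fixed rank. Engel and Tayou \cite{ET} prove the conjecture for $\Q$-anisotropic monodromy. In Theorem \ref{structure} the rank over $\Z$ is unbounded, so infinitely many of Simpson's loci have to be controlled at once. Arithmetic is needed even for a single locus: Hu and Zuo \cite{HZ} give rank two real representations for which the image of $\NL(\rho)$ in $\sM_g$ is not algebraic.
\end{remark}

We replace a Galois orbit of representations by a probability measure on the character variety and pass to a limit. The limit satisfies the inequalities familiar from the Schur--Siegel--Smyth trace problem (see \cite{Sm}). These force it to fill out a real family of variations of Hodge structure of the largest possible dimension, and that family accounts for infinitely many of the given curves at once. The difficulty is to show that nothing is lost in the limit when the curves degenerate. Algebraicity then follows from the definable Chow theorem, as in \cite{BKT}.

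We can treat non-semisimple monodromy around vanishing cycles only in rank two. We are therefore unable to prove the following

\begin{conjecture}
Theorem \ref{main} (ii) holds without the assumption of compact type.
\end{conjecture}

Here is the plan. Section 2 introduces arithmetic measures. Section 3 contains an estimate for period maps on long cylinders and a definability result. In Section 4 we bound the monodromy along a degenerating sequence of curves. The two theorems are deduced in Section 5.

\section{Arithmetic measures on character varieties}

Let $M=\mathrm{Hom}(\Gamma,\mathrm{GL}_r)/\!/\mathrm{GL}_r$, an affine variety over $\Q$. Its complex points are the semisimple representations. Let $R\subset\Q[M]$ be the subring generated by the coefficients of the characteristic polynomials of all $\rho(\gamma)$. Fix traces $x_j=\tr\rho(\gamma_j)$, $1\leq j\leq m$, which generate $\Q[M]$, and set
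$$\|\rho\|=\max(2,|x_1(\rho)|,\dots,|x_m(\rho)|).$$
The letter $Z$ denotes a $\Q$-irreducible closed subvariety of $M$. A point of $Z(\C)$ is \emph{generic} if it lies in no proper closed $\Q$-subvariety. \emph{Definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. The letter $C$ denotes constants which may change from line to line.

\begin{definition}
An \emph{arithmetic measure} on $Z$ is a Borel probability measure $\mu$ on $Z(\C)$, invariant under complex conjugation, such that $\log\|\rho\|$ is integrable and
$$\int\log|f|\,d\mu\geq0\qquad\text{for all }f\in R\text{ with }f|_Z\neq0.$$
\end{definition}

If the eigenvalues of $\rho$ are algebraic integers, then the uniform measure on its Galois orbit is arithmetic. Two facts are immediate from the definition. First, $\mu$-almost every point is generic. Second, for $f\in R$,
\begin{equation}\label{vanish}
|f|\leq1/2\ \text{ $\mu$-almost everywhere}\quad\Longrightarrow\quad f|_Z=0.
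\end{equation}

Let $\mu_i$ be arithmetic measures on $Z_i$. We write $Z_i\to Z$ if $Z_i\subset Z$ for all $i$ and each proper closed subvariety of $Z$ contains $Z_i$ for only finitely many $i$. This can always be arranged by passing to a subsequence: take $Z$ minimal among the closed subsets containing $Z_i$ for infinitely many $i$. A constructible condition over $\Q$ then holds generically on $Z$ if and only if it holds generically on $Z_i$ for large $i$.

A function $\varphi\geq0$ is called \emph{uniformly integrable} if
$$\lim_{T\to\infty}\limsup_{i\to\infty}\int_{\varphi>T}\varphi\,d\mu_i=0.$$

\begin{lemma}\label{limit}
Suppose that $Z_i\to Z$ and that $\int\log\|\rho\|\,d\mu_i$ is bounded. Then a subsequence converges weakly to a conjugation invariant probability measure $\mu$ on $Z(\C)$, for which $\log\|\rho\|$ is integrable and
\begin{equation}\label{weak}
\int\log|f|\,d\mu\geq-C\deg f\qquad\text{for all }f\in\Z[x_1,\dots,x_m]\text{ with }f|_Z\neq0.
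\end{equation}
If $\log\|\rho\|$ is uniformly integrable, then $\mu$ is arithmetic.
\end{lemma}
\begin{proof}
The sequence is tight because $\|\rho\|$ is proper. Let $f\in R$ be nonzero on $Z$, and write it as a polynomial of degree $k$ in the $x_j$. It is nonzero on $Z_i$ for large $i$. The function $\log|f|-k\log\|\rho\|$ is upper semicontinuous and bounded above, so
$$\int(\log|f|-k\log\|\rho\|)\,d\mu\geq-k\limsup_i\int\log\|\rho\|\,d\mu_i.$$
This gives \eqref{weak}. Under uniform integrability the integrals on the right converge to $\int\log\|\rho\|\,d\mu$, which gives the last assertion.
\end{proof}

The next lemma is an auxiliary polynomial argument in the tradition of Fekete and Bombieri--Pila \cite{BP}.

\begin{lemma}\label{small}
Let $\mu$ be a limit as in Lemma \ref{limit}, and let $n=\dim Z$.
\begin{itemize}
\item[(i)] Every definable subset of $Z(\C)$ of real dimension less than $n$ has measure zero.
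\item[(ii)] The support of $\mu$ is Zariski dense in $Z_\C$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We may assume $n\geq1$. By analytic cell decomposition \cite{DM}, it suffices to treat a set $L=\phi([-1,1]^{n-1})$, where $\phi$ is a holomorphic map to $\C^m$ from a neighbourhood of the closed polydisc of radius $3$.

For large $k$ there are at least $k^n/C$ monomials of degree $\leq k$ which are linearly independent on $Z$. Their combinations $f$ with integer coefficients in $[0,e^k]$ number at least $\exp(k^{n+1}/C)$, and satisfy $|f\circ\phi|\leq e^{Ck}$ on the polydisc. Fix an integer $B$. Record, with precision $e^{-2Bk}$, the Taylor coefficients of $f\circ\phi$ of order $\leq Bk$ in each variable. There are $\exp(O_B(k^n))$ possible records, so for large $k$ two of our polynomials have the same record. Their difference $f$ is nonzero on $Z$. By Cauchy's estimates,
$$|f|\leq e^{(C-B)k}\ \text{ on }L,\qquad |f|\leq e^{Ck}\|\rho\|^k\ \text{ everywhere},$$
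with $C$ independent of $B$. Now \eqref{weak} gives $B\mu(L)\leq C$, and $B$ is arbitrary.

(ii) Otherwise, by conjugation invariance, some real polynomial vanishes on the support but not on $Z$. Write it on $Z$ as $\sum c_j\mathfrak m_j$, with monomials $\mathfrak m_j$ of degree $\leq k$ which are independent on $Z$. For any $\epsilon>0$, Dirichlet's theorem gives a nonzero integer vector $(p_j)$ within $\epsilon$ of a multiple of $(c_j)$. Then $|\sum p_j\mathfrak m_j|\leq C\epsilon\|\rho\|^k$ on the support. For small $\epsilon$ this contradicts \eqref{weak}.
\end{proof}

For an invertible matrix $G$, let $\delta(G)$ be the minimum of $1/2$ and the numbers $|1-\lambda/\lambda'|$, where $\lambda\neq\lambda'$ are eigenvalues of $G$. The following is a variant of the equidistribution of small points \cite{Bi}.

\begin{lemma}\label{gap}
Let $\gamma\in\Gamma$ and $\eta_i\to0$. Suppose that the eigenvalues $\lambda$ of $\rho(\gamma)$ satisfy $|\log|\lambda||\leq\eta_i$ for $\mu_i$-almost all $\rho$. Then $\log(1/\delta(\rho(\gamma)))$ is uniformly integrable.
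\end{lemma}
\begin{proof}
Fix $n\geq2$ and let $\Delta(\zeta)=\prod_{0\leq j<k<n}(\zeta^k-\zeta^j)$. Let $\zeta$ be a ratio of two eigenvalues, and let $i$ be large. Hadamard's inequality for the Vandermonde determinant gives $|\Delta(\zeta)|\leq n^n$. If $0<|1-\zeta|\leq(2n)^{-2}$, then each factor of $\Delta(\zeta)$ is nonzero and has modulus at most $2n|1-\zeta|\leq|1-\zeta|^{1/2}$.

Let $f\in R$ be the lowest coefficient of the characteristic polynomial of $\Delta(\mathrm{Ad}\,\rho(\gamma))$ which is nonzero on $Z_i$. At a generic point, $\pm f$ is the product of the nonzero numbers among the $r^2$ values $\Delta(\zeta)$. Thus $\int\log|f|\,d\mu_i\geq0$ implies
$$\frac{n(n-1)}4\int_{\delta\leq(2n)^{-2}}\log(1/\delta)\,d\mu_i\leq r^2n\log n$$
for large $i$. Let $n\to\infty$.
\end{proof}

The last lemma of this section follows the proof of Breuillard's height gap theorem given by Chen, Hurtado and Lee \cite{CHL}.

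\begin{lemma}\label{unitary}
Suppose that an arithmetic measure on $Z$ is concentrated on unitary representations. Then every irreducible $\rho\in Z(\C)$ which underlies a VHS on some $X_t$ is unitary.
\end{lemma}
\begin{proof}
By Thom \cite{Th}, there is a nontrivial word $w$ in two letters such that $\|w(a,b)-1\|\leq1/(2r)$ for all $a,b\in\mathrm U(r)$. By \eqref{vanish}, $\tr\rho(w(\alpha,\beta)\gamma)=\tr\rho(\gamma)$ on $Z$ for all $\alpha,\beta,\gamma\in\Gamma$. For irreducible $\rho$, Burnside's theorem gives $\rho(w(\alpha,\beta))=1$. So $\rho(\Gamma)$ is virtually solvable, by the Tits alternative. Being semisimple, $\rho$ splits into characters on a finite cover. These underlie VHS by \cite[1.13]{De}, so they are unitary.
\end{proof}

\section{Variations of Hodge structure on degenerating curves}

Let $M^{\mathrm{irr}}\subset M(\C)$ be the locus of irreducible representations. Let $K_t\subset M^{\mathrm{irr}}$ consist of those which underlie a VHS on $X_t$. We use three standard facts.
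\begin{itemize}
\item[(H1)] A point $\rho\in K_t$ has an equivariant horizontal holomorphic period map $\tilde X_t\to D$, where $D=\mathrm U(p,q)/\prod\mathrm U(h^j)$ belongs to a finite list depending on $r$. Horizontal holomorphic maps to $D$ are $C$-Lipschitz for the Poincar\'e metric \cite{GS}. Moreover $|\tr G|\leq r\exp(C\dist(F,GF))$ for $G\in\mathrm U(p,q)$ and $F\in D$.
\item[(H2)] $K_t$ is a closed real analytic subset of $M^{\mathrm{irr}}$, fixed pointwise by $\iota:\rho\mapsto\bar\rho^\vee$. Indeed, it corresponds to the fixed locus of $\C^*$ on stable Higgs bundles \cite[\S4]{Si92}, and the correspondence is real analytic since it comes from a hyperk\"ahler structure \cite{Fu}.
\item[(H3)] $\NL(\rho)$ is a closed complex analytic subset of $\sT$.
\end{itemize}
For (H3), compare \cite[Theorem 12.1]{Si97}; integrality plays no role. The period maps for $\rho$ form a relative Douady space over $\sT$. Since $\rho$ is irreducible, the points of $D$ with bounded displacement under a set of generators form a bounded set. So this Douady space is proper over $\sT$ by (H1) and Ascoli's theorem, and Remmert's theorem applies.

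Engel and Tayou \cite{ET} bound period maps across collars by subharmonicity. We need a bound whose dependence on the eigenvalues is explicit.

\begin{lemma}\label{neck}
Let $F:\{-1/10<\im z<\ell+1/10\}\to D$ be horizontal and holomorphic, with $F(z+1)=GF(z)$ for a semisimple $G\in\mathrm U(p,q)$. Then the image of the segment $[0,i\ell]$ has length at most $C\log(1/\delta(G))$, where $C$ depends only on $D$.
\end{lemma}
\begin{proof}
Let $\delta$ be the minimum of $\delta(G)$ and a small constant, and put $k=2r+3$. Let $m(y)$ be the maximum of $|dF|$ on the line $\im z=y$. By (H1),
\begin{equation}\label{schwarz}
m(y)\leq C/(1+\min(y,\ell-y)).
\end{equation}
Let $\epsilon$ be the maximum of $m$ on a window $|y-y_0|\leq\delta^{-2}$ inside $[0,\ell]$. We claim that $\epsilon\leq\delta^k$ implies $m(y_0)\leq\epsilon/2$.

Take $z_0$ with $\im z_0=y_0$, and use the Hodge norm at $z_0$. Let $E$ be the operator giving the Hodge grading there. Then $G$ is within $C\epsilon$ of an isometry commuting with $E$. The spectral projectors $P_\lambda$ of $G$ are polynomials in $G$ with coefficients $O(\delta^{-r})$. Hence $E'=\sum P_\lambda EP_\lambda$ commutes with $G$, and $\|E'-E\|\leq C\epsilon\delta^{-2r}$. Grouping the eigenvalues of $E'$ near each integer gives a $G$-stable splitting close to the Hodge splitting.

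Let $F'$ be the associated flag, and $\mathfrak n$ the Lie algebra of operators which lower the new grading. The map $\xi\mapsto\exp(\xi)F'$ is a chart from $\mathfrak n$ in which $G$ acts linearly, by $\mathrm{Ad}\,G$. On the part of the window where $|\re(z-z_0)|\leq1$, the map $F$ stays within $C\epsilon\delta^{-2}$ of $F(z_0)$. There we may write $F=\exp(\xi)F'$, with $|\xi'|$ comparable to $|dF|$ and $\xi(z+1)=\mathrm{Ad}(G)\xi(z)$.

The component $P_\lambda\xi'P_{\lambda'}$ is a series in the functions $e^{2\pi i(\kappa+n)z}$, $n\in\Z$, where $e^{2\pi i\kappa}=\lambda/\lambda'$ and $|\im\kappa|\leq C\epsilon$. If $\lambda=\lambda'$, it is the derivative of a periodic function and has no constant term. So every exponent which occurs satisfies $|\re(\kappa+n)|\geq\delta/C$. Estimating each coefficient on the top or the bottom of the window, we get
$$|\xi'(z_0)|\leq C\delta^{-2r}e^{-1/(C\delta)}\epsilon.$$
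This proves the claim, since $\delta$ is small.

By \eqref{schwarz}, $m\leq\delta^k$ at distance at least $y_1=C\delta^{-k}$ from the ends. By the claim and induction, $m\leq2^{-j}\delta^k$ at distance at least $y_1+j\delta^{-2}$. Thus the middle part of the segment contributes $O(1)$ to the length. The two end parts contribute $O(\log y_1)$ by \eqref{schwarz}.
\end{proof}

Recall the plumbing coordinates near a stable curve \cite[Chapter XI]{ACG}. Let $Y_s$ be a versal deformation of its pointed normalization. For each node $e$, choose coordinate discs $|z_e|<2$ and $|w_e|<2$ at the two branches, all disjoint. Gluing by
$$z_ew_e=q_e=e^{2\pi i\tau_e}$$
gives a smooth curve. Its \emph{neck} $|q_e|\leq|z_e|\leq1$ is a flat cylinder of circumference one and length $\ell_e=\im\tau_e$. A \emph{chart} is a set
$$\Omega=\{(s,\tau):\ |s|\leq\epsilon,\ \ 0\leq\re\tau_e\leq1,\ \ \im\tau_e\geq1/\epsilon\},$$
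mapped to $\sT$ by a choice of marking. We do not distinguish between a subset of $\sT$ and its preimage in $\Omega$. The map $\Omega\to\sM_g$ is definable, and finitely many charts cover $\sM_g$. The charts without nodes give neighbourhoods of all points of $\sT$.

The next result is in the spirit of \cite{BM}, which treats a fixed flat bundle.

\begin{prop}\label{definable}
Let $\Omega$ be a chart and $B\subset M^{\mathrm{irr}}$ a compact semialgebraic set. Then $\{(t,\rho)\in\Omega\times B:\rho\in K_t\}$ is definable.
\end{prop}
\begin{proof}
Lift $B$ to a compact semialgebraic set of homomorphisms. By compactness we may work near one value $(s_0,q_0,\rho_0)$. We may assume $q_0=0$, by absorbing the other necks into $Y_s$.

Write the monodromy around a neck as $e^{2\pi iA}$, with $A$ holomorphic in $\rho$. If $\rho\in K_t$, the eigenvalues $\alpha$ of $A$ satisfy $|\im\alpha|\leq C/\ell$, by \eqref{schwarz}. We restrict to the definable set where this holds. Then $q^{\pm A}$ is definable, and so is $z^{\pm A}$ for $|q|/2\leq|z|\leq2$ and bounded $\arg z$. Indeed, the numbers $\alpha\log q$ and $\alpha\log z$ have bounded imaginary parts.

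Let $V$ be the flat bundle of $\rho$. Fix a marked point $x_0$ outside the discs, and put $N=2g(r+1)$. We show that the sections of $V(Nx_0)$ form a definable family of functions. In a flat frame on a neck, a section has the form
$$z^A\sum a_nz^n=w^{-A}\sum b_nw^n,\qquad b_{-n}=q^{n+A}a_n.$$
Fix $n_0>\|A\|+1$, so that the matrices $J^\pm=q^{n_0\pm A}$ are small. For the moment, regard $J^\pm$ as independent parameters and drop the relations with $|n|<n_0$. The unknowns on the neck are then $(a_n)_{n>-n_0}$ and $(b_n)_{n>-n_0}$. They define a section on each of the two boundary annuli, by
\begin{gather*}
z^A\Big(\sum_{n>-n_0}a_nz^n+\sum_{n\geq n_0}q^{n-n_0}J^-b_nz^{-n}\Big),\\
w^{-A}\Big(\sum_{n>-n_0}b_nw^n+\sum_{n\geq n_0}q^{n-n_0}J^+a_nw^{-n}\Big).
\end{gather*}

Cover $Y_s$ by the discs $|z_e|<3/2$, $|w_e|<3/2$ and finitely many discs avoiding $|z_e|\leq1/2$, $|w_e|\leq1/2$. Call all these discs $U_j$, and choose a shrinking $U_j'\Subset U_j$. After clearing the allowed poles, the unknowns lie in a sum of Bergman spaces. Agreement on the sets $U_j\cap U_k'$ is the kernel of a bounded operator $L_p$ between fixed Hilbert spaces, holomorphic in $p=(s,q,\rho,J^\pm)$.

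At the central parameter $p_0$, the norm of an unknown near $\partial U_j$ is controlled by $L_{p_0}$ and by the restrictions to the $U_k'$. These restrictions are compact operators. So $L_{p_0}$ has closed range and a kernel of finite dimension $k$. Solving the projection of $L_pu=0$ to that range gives holomorphically varying linear maps $\Phi_p$ on $\C^k$ whose images contain $\ker L_p$. The remaining condition $L_p\Phi_pv=0$ defines an analytic subset of a finite-dimensional space.

Now substitute $J^\pm=q^{n_0\pm A}$ and impose the finitely many dropped relations. We obtain a definable parameter space for the sections of $V(Nx_0)$. Their values are definable away from the necks. They are also definable on the necks, where they equal
$$z^A\sum_{n>-n_0}a_nz^n+w^{-A}\sum_{n\geq n_0}b_nw^n.$$

Finally, suppose $\rho\in K_t$. Stability of the Higgs bundle shows that the Harder--Narasimhan slopes of the Hodge bundles, hence of each $F^p$, are at least $-r(2g-2)$. So $F^p(Nx_0)$ is globally generated. It follows that $\rho\in K_t$ if and only if there exist Hodge numbers, a $\rho$-invariant Hermitian form, and $r$ generically independent sections of $V(Nx_0)$, such that the flag they span, extended by continuity, is horizontal and polarized everywhere. This is a first order condition on definable data.
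\end{proof}

\section{Boundedness of the monodromy}

\begin{definition}
An arithmetic measure $\mu$ on $Z$ is \emph{admissible} if it is not concentrated on unitary representations, and the generic points of $Z$ are irreducible and, when $r>2$, of compact type. We set
$$T(\mu)=\{t\in\sT:\mu(K_t)=1\}.$$
\end{definition}

\begin{theorem}\label{bounded}
Let $\Omega$ be a chart, let $\mu_i$ be admissible measures on $Z_i$, and let $t_i\in\Omega\cap T(\mu_i)$. Along a subsequence, $\log\|\rho\|$ is uniformly integrable.
\end{theorem}

The proof occupies the rest of this section. We may assume that $Z_i\to Z$ and that the coordinates $(s,q)$ of $t_i$ converge. From now on, \emph{neck} refers only to those with $\ell_e\to\infty$. All statements are made for large $i$ and $\mu_i$-almost all $\rho$, with constants independent of $i$ and $\rho$.

Give $X=X_{t_i}$ a conformal metric which is the flat one near the necks and converges smoothly on the rest. A \emph{standard path} consists of boundedly many arcs of bounded length outside the necks, and boundedly many straight crossings of necks. Since $\re\tau_e$ is bounded, the elements $\gamma_j$ defining $\|\rho\|$ are represented by standard loops. Let $\gamma_e$ be the core of the neck $e$, and put
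$$\Lambda(\rho)=1+\sum_e\log\big(1/\delta(\rho(\gamma_e))\big).$$
By \eqref{schwarz} and Lemma \ref{gap}, $\Lambda$ is uniformly integrable. So it suffices to prove
\begin{equation}\label{goal}
\log\|\rho\|\leq C\Lambda(\rho).
\end{equation}
If every $\rho(\gamma_e)$ is generically semisimple on $Z$, this follows from (H1) and Lemma \ref{neck}, applied along standard loops. This finishes the case $r>2$.

Assume now that $r=2$, and that the set $\sP$ of necks with generically non-semisimple monodromy is nonempty. Then $\rho$ is not unitary. Its period map is a holomorphic map $f:\tilde X\to\HH$ to the upper half plane, and $\gamma_e$ acts parabolically for $e\in\sP$.

Removing the open necks in $\sP$ cuts $X$ into \emph{blocks}. Call a block an \emph{exit} if $\rho$ is irreducible on it, and \emph{inner} otherwise. The group of an inner block fixes exactly one point of $\mathbb P^1$, namely the fixed point of each adjacent parabolic element. Let $W$ be a component of the complement of the exits, and $\tilde W$ a component of its preimage in $\tilde X$. It follows that $\pi_1(W)$ fixes a point of $\partial\HH$. In particular exits exist, since $\rho$ is irreducible.

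When working on $\tilde W$, we place this fixed point at $\infty$. An element $\gamma\in\pi_1(W)$ then multiplies the positive harmonic function $y=\im f$ by a constant $\varepsilon(\gamma)>0$. We have
$$\tr\rho(\gamma)\,\tr\rho(\gamma^{-1})-4=(\varepsilon(\gamma)-1)^2/\varepsilon(\gamma).$$
Therefore \eqref{vanish} gives
\begin{equation}\label{multiplier}
|\log\varepsilon(\gamma)|\leq1/2\ \text{ almost everywhere}\quad\Longrightarrow\quad\varepsilon(\gamma)=1.
\end{equation}

On a neck $e$ in $W$, with coordinate $0\leq\im z\leq\ell_e$, we have $f(z+1)=f(z)+c_e$. Here $c_e\neq0$ if $e\in\sP$. If $e\notin\sP$, the formula holds with $c_e=0$, by \eqref{schwarz}, \eqref{multiplier} and semisimplicity. The mean of $y$ over a circle is an affine function of $\im z$ with slope $c_e$. By Harnack's inequality, $y$ is comparable to this mean. The function $f'-c_e$ has mean zero, so its Fourier modes decay exponentially away from the ends. Thus
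\begin{equation}\label{cross}
f(i\ell_e)-f(0)=ic_e\ell_e+O\big(\text{maximum of $|f'|$ on the two end circles}\big).
\end{equation}

Let $\sG$ be the metric graph whose vertices are the blocks and whose edges are the necks $e\in\sP$, of length $\ell_e$. There is a natural projection $X\to\sG$. For $x\in X$, let $d(x)$ be one plus the distance in $\sG$ from $x$ to the set of exits. Note that $d\to\infty$ on inner blocks.

\subsection*{Step 1: A gradient estimate}
We claim that on $\tilde W$
\begin{equation}\label{gradient}
|df|\leq Cy/d.
\end{equation}
We also claim that on each inner block, $y$ is single valued and comparable to a constant.

Fix $x\in W$ and write $d=d(x)$. For bounded $d$, the estimate is the Schwarz lemma. So let $d$ be large. Let $\chi$ be the piecewise linear function of the distance from $x$ in $\sG$ which is $1$ up to $d/4$ and $0$ beyond $d/2$. The form $d\log y$ is single valued, and $\Delta\log y=-|\nabla\log y|^2$. Integrating by parts, we get
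$$\int\chi^2|\nabla\log y|^2\leq4\int|\nabla\chi|^2\leq C/d.$$

Let $W'$ be the preimage of the ball of radius $\eta d$ about $x$, for a small constant $\eta$. We apply interior estimates for harmonic functions on $W'$. The function $\log y$ varies by $O(d^{-1/2})$ along a bounded arc, and by $O(\eta^{1/2})$ along a straight segment of a neck in $\sP$. Between the two ends of any other neck it changes by $O(d^{-1/2})$, because the mean of $y$ is constant there. The group $\pi_1(W')$ is generated by loops, independent of $\rho$, made of boundedly many such pieces. For small $\eta$ and large $d$, \eqref{multiplier} shows that $y$ is single valued on $W'$. Moreover $y\asymp y(x)$ there. This proves the second claim.

Choose a radius between $\eta d/4$ and $\eta d/2$ which differs by at least $d/C$ from the distance of $x$ to every vertex. Let $W''$ be the preimage of the closed ball of that radius. Its boundary circles are at distance at least $d/C$ from the ends of their necks. So $|\nabla y|\leq Cy(x)/d$ near $\partial W''$, by \eqref{schwarz}. Green's formula, applied to a truncation of $y$, gives
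$$\int_{W''\cap\{\alpha<y<\beta\}}|\nabla y|^2\leq C(\beta-\alpha)\,y(x)/d\qquad(\alpha<\beta).$$
Let $m$ be the maximum of $|\nabla y|$ on $W''$. If it is attained near the boundary, we are done. Otherwise take a disc of fixed small radius about a maximum point. On it, $y$ ranges in an interval of length at most $m$. The mean value inequality then gives $m^2\leq Cm\,y(x)/d$. This proves \eqref{gradient}.

\subsection*{Step 2: A bound in the mean}
Let $v$ be a lifted block contained in or adjacent to $\tilde W$. Let $y_v$ be the value of $y$ at a base point of $v$. We choose base points equivariantly, and on $\partial\tilde W$ when $v$ is an exit. Put $a_v=y_v/d(v)$. If $e\in\sP$ has $v$ as an end, then \eqref{gradient} gives $|c_e|\leq Ca_v$. Integrality provides a reverse inequality, as follows.

Take a shortest path in $\sG$ from an exit $u$ to $v$, and lift it. If it crosses a neck of length $\ell$ from $v'$ to $v''$, then $d(v'')=d(v')+\ell$. Therefore
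$$y_{v''}\leq C(y_{v'}+a_{v'}\ell)=Ca_{v'}d(v'').$$
Hence $a_v\leq Ca_u$.

The group of $u$ is irreducible. So it contains a standard loop $\beta$ which generically does not fix $\infty$. Let $b\neq0$ be the lower left entry of a matrix in $\mathrm{SL}_2(\R)$ representing $\beta$. By Lemma \ref{neck}, $\beta$ moves a point of imaginary part $a_u$ by at most $C\Lambda$. Thus $|b|a_u\leq e^{C\Lambda}$, and
$$-C\leq\log(a_v/|c_e|)\leq C\Lambda-\log|c_eb|.$$
Now $(c_eb)^2=\tr\rho([\gamma_e,\beta])-2$ is an element of $R$ which is nonzero on $Z_i$. So $\int\log|c_eb|\,d\mu_i\geq0$. Summing over the ends of the necks in $\sP$, we obtain
\begin{equation}\label{theta}
\int\Theta\,d\mu_i\leq C,\qquad\text{where}\quad\Theta=\Lambda+\sum_{(e,v)}\big|\log(a_v/|c_e|)\big|.
\end{equation}

Define an equivariant map $\hat f:\tilde X\to\HH$ by $\hat f=f$ over the exits and $\hat f=\re f+iy/d$ on each $\tilde W$. Compare its values at the endpoints of each piece of a standard path. In an exit, their distance is $O(\Lambda)$. In an inner block it is $O(1)$, by \eqref{gradient} and \eqref{cross}. Across a neck in $\sP$ from $v$ to $w$, the real part changes by $O(a_v+a_w)$, while the imaginary parts are comparable to $a_v$ and $a_w$. So the distance is $O(\Theta)$. We conclude that $\log\|\rho\|\leq C\Theta$.

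By \eqref{theta} and Lemma \ref{limit}, we may assume that $\mu_i$ converges to a measure $\mu$ satisfying \eqref{weak}. We do not yet know that $\mu$ is arithmetic.

\subsection*{Step 3: A linear relation between the lengths}
Let $L(\rho)\subset\C^\sP$ be the space of vectors $\lambda$ with the following property. For each $W$ there are numbers $\kappa_v$, indexed by the lifted blocks in or adjacent to $\tilde W$, such that
\begin{equation}\label{kappa}
\kappa_v=0\ \text{ for exits},\qquad\kappa_{\gamma v}=\varepsilon(\gamma)\kappa_v,\qquad\kappa_w-\kappa_v=\lambda_ec_e.
\end{equation}
Here $\gamma\in\pi_1(W)$, and $e$ runs from $v$ to $w$. This is a finite linear system. It makes sense for a general complex point of $Z$, using any affine coordinate in which the fixed point of $\pi_1(W)$ is $\infty$. Hence $L$ is an algebraic vector bundle, defined over $\Q$, on a dense open subset $Z'\subset Z$. The space $L_0=\bigcap_{\rho\in Z'(\C)}L(\rho)$ is defined over $\Q$.

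Take $\kappa_v=y_v$ for inner blocks, which is allowed by Step 1. For exits we have $y_v=a_v$. So \eqref{gradient} and \eqref{cross} give $\kappa_w-\kappa_v=c_e\ell_e+O(a_v+a_w)$. In other words, the vector $\ell=(\ell_e)$ satisfies
$$\dist(\ell,L(\rho))\leq Ce^{\Theta(\rho)}.$$

By Lemma \ref{small} (ii), there are points $\rho_1,\dots,\rho_k\in Z'(\C)$ in the support of $\mu$ with $\bigcap L(\rho_j)=L_0$. For all $\rho_j'$ in small fixed neighbourhoods of the $\rho_j$, continuity gives
$$\dist(\ell,L_0)\leq C\max_j\dist(\ell,L(\rho_j')).$$
These neighbourhoods have $\mu_i$-measure bounded below. By \eqref{theta}, we can choose the $\rho_j'$ with $\Theta(\rho_j')\leq C$. Thus $\dist(\ell,L_0)\leq C$.

Since every $\ell_e$ tends to infinity, $L_0$ contains a vector with positive entries. After subtracting a fixed multiple of it, we can write
$$\ell=\lambda+\ell',\qquad\lambda\in L_0\cap\R_{>0}^\sP,\qquad2\leq\ell_e'\leq C.$$
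The point is that $\lambda$ does not depend on $\rho$.

\subsection*{Step 4: Shortening the necks}
Choose a solution of \eqref{kappa} for this $\lambda$. Taking real parts, we may assume it is real. Let $U_v$ be the block $v$ together with a collar of length one in each adjacent neck. For $0\leq\theta\leq1$ define
$$f_v^\theta=f-i\theta\kappa_v\quad\text{on the lift of }U_v.$$
This family of maps is equivariant, and $f_v^\theta=f$ for exits. We are moving backwards along a nilpotent orbit, in the sense of \cite{Sc}. We claim that $\im f_v^\theta>0$ on $U_v$ for all $v$ and all $\theta$.

The condition is open in $\theta$ and holds for $\theta=0$. To see that it is closed, suppose that $\im f_v^\theta\geq0$ for all $v$. Let $e$ run from $v$ to $w$. Let $A_v$ and $A_w$ be the means of $\im f_v^\theta$ and $\im f_w^\theta$ on the respective end circles. By \eqref{kappa},
$$A_w-A_v=c_e\ell^\theta,\qquad\text{where }\ \ell^\theta=\ell_e-\theta\lambda_e\in[2,\ell_e].$$
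So the mean of $\im f_v^\theta$ on the boundary circle $\im z=1$ of $U_v$ is
$$(1-1/\ell^\theta)A_v+A_w/\ell^\theta.$$

By nonnegativity, the nonconstant Fourier coefficients of $y$ on the two end circles are bounded by $A_v$ and $A_w$. Their total contribution on $\im z=1$ is at most
$$3e^{-2\pi}A_v+3e^{-2\pi(\ell_e-1)}A_w,$$
which is at most half of the mean. Thus $\im f_v^\theta>0$ on this circle as soon as $A_v$ or $A_w$ is positive.

Suppose that $\im f_w^\theta>0$ on $U_w$. Then $\im f_v^\theta$ is not identically zero. By the minimum principle it is positive in the interior of $U_v$, and hence, by what we have just shown, on every boundary circle. Positivity holds on the exits and $\sG$ is connected, so the claim follows.

Take $\theta=1$. Each $f_v^1$ maps to $\HH$. By (H1) and Lemma \ref{neck}, it moves by $O(\Lambda)$ along a standard path in $v$. Now let $e\in\sP$ run from $v$ to $w$. On the end circle at $v$, the Schwarz lemma gives $\im f_v^1\asymp A_v$ and $|f'|\leq CA_v$, and similarly at $w$. In particular $|c_e|\leq C\min(A_v,A_w)$. Since $A_w-A_v=c_e\ell_e'$, we get $A_v\asymp A_w$. By \eqref{cross},
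$$f_w^1(i\ell_e)-f_v^1(0)=ic_e\ell_e'+O(A_v)=O(A_v).$$
So these two points of $\HH$ are at bounded distance. Following a standard loop, we find that $\rho(\gamma_j)$ moves some point of $\HH$ by $O(\Lambda)$. This proves \eqref{goal}, and Theorem \ref{bounded}. \qed

\section{Proof of main result}

Suppose that $Z$ has dimension $n$, is stable under duality, and meets $M^{\mathrm{irr}}$. Let $Z^\circ$ be the set of smooth points of $Z(\C)\cap M^{\mathrm{irr}}$. The involution $\iota$ of (H2) is antiholomorphic on $Z^\circ$. Its fixed locus, if nonempty, is a semialgebraic real analytic manifold of dimension $n$. We call its finitely many connected components the \emph{cells} of $Z$. For a cell $S$, set
$$T(S)=\bigcap_{\rho\in S}\NL(\rho).$$
This is a closed analytic subset of $\sT$, by (H3). By (H2), $t\in T(S)$ as soon as $K_t$ contains a nonempty open subset of $S$. Hence $T(S)\cap\Omega$ is definable for every chart $\Omega$, by Proposition \ref{definable}.

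\begin{prop}\label{stable}
Let $\mu_i$ be admissible and $t_i\in\Omega\cap T(\mu_i)$. Along a subsequence, $\mu_i$ converges to an admissible measure $\mu$ on some $Z$, concentrated on the cells of $Z$, and $t_i\in T(S)$ for every cell $S$ with $\mu(S)>0$. In particular $t_i\in T(\mu)$.
\end{prop}
\begin{proof}
By Theorem \ref{bounded} and Lemma \ref{limit}, we may assume that $Z_i\to Z$ and that $\mu_i$ converges to an arithmetic measure $\mu$ on $Z$. Irreducibility is a constructible condition, and so is the semisimplicity of each $\rho(\gamma)$. These properties therefore pass from the generic points of the $Z_i$ to those of $Z$. The variety $Z$ contains an irreducible non-unitary VHS. By Lemma \ref{unitary}, $\mu$ is admissible.

The measure $\mu$ is concentrated on generic points fixed by $\iota$. So $Z$ is stable under duality, and $\mu$ is concentrated on its cells.

Let $\mu(S)>0$, and suppose that $t_i\notin T(S)$ for infinitely many $i$. Choose a compact semialgebraic set $B\subset Z^\circ$ which meets no other cell and whose interior has positive measure. For these $i$, the sets $K_{t_i}\cap B$ have dimension less than $n$. They are compact, nonempty for large $i$, and belong to one definable family by Proposition \ref{definable}. Pass to a Hausdorff limit $L$.

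A Hausdorff limit of compact members of a bounded definable family is definable, and its dimension is at most the maximum of their dimensions \cite{vdD}. So $\mu(L)=0$, by Lemma \ref{small} (i). On the other hand, weak convergence shows that the restriction of $\mu$ to the interior of $B$ is concentrated on $L$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $\tilde H\subset\sT$ be the union of the sets $T(\mu)$ over all admissible $\mu$. It is invariant under the mapping class group, which acts on $M$ by automorphisms preserving $R$.

Proposition \ref{stable}, applied to a constant sequence, shows that every nonempty $T(\mu)$ satisfies
$$T(\mu)=\bigcap_{\mu(S)>0}T(S).$$
So $T(\mu)$ is closed, analytic, and definable in each chart. There are countably many $Z$, each with finitely many cells. Hence there are only countably many distinct sets $T(\mu)$, say $T_1,T_2,\dots$.

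We claim that finitely many of them cover $\tilde H\cap\Omega$, for each chart $\Omega$. If not, choose $t_i\in\tilde H\cap\Omega$ outside $T_1\cup\dots\cup T_i$. By Proposition \ref{stable}, a single $T_j$ contains $t_i$ for infinitely many $i$, which is absurd.

It follows that $\tilde H$ is a closed analytic subset of $\sT$. Its image $H_r\subset\sM_g$ is closed, analytic and definable. By the theorem of Peterzil and Starchenko \cite{PS}, such a subset of a quasi-projective variety is algebraic.

Each irreducible component of $\tilde H$ lies in some $T(\mu)$, by Baire's theorem. Some cell of positive measure contains a non-unitary $\rho$, and then $T(\mu)\subset\NL(\rho)$. This proves (ii).

For (i), let $\rho$ be a local system on $X_t$ as in the statement, and let $\mu$ be the uniform measure on its Galois orbit. Suppose all conjugates of $\rho$ were unitary. Its traces would then be integers of a fixed number field with bounded conjugates, and so take finitely many values. By Burnside's theorem $\rho$ would have finite image, contrary to assumption. Hence $\mu$ is admissible, and $t\in T(\mu)$.
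\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the following theorem of Landesman and Litt \cite[\S1.2]{LL}: a flat bundle of rank less than $2\sqrt{g+1}$ has unitary monodromy if its isomonodromic deformation to an analytically general nearby curve underlies a VHS. Together with Theorem \ref{structure} (ii), it shows that $H_r\neq\sM_g$ for $2\leq r<2\sqrt{g+1}$. This range includes $r=2$. Let $U$ be the complement of these finitely many sets.

A Hodge integral local system is semisimple, and its irreducible summands are Hodge integral \cite[1.12--1.13]{De}. Being of compact type also passes to summands. Summands of rank one have finite monodromy by Kronecker's theorem. On a curve in $U$, the other summands have finite monodromy by Theorem \ref{structure} (i).
\end{proof}

\end{document}
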